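\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\allowdisplaybreaks
\numberwithin{equation}{section}
\begin{document}

\title[Recurrence for lattice SDEs with L\'evy noise]
{Recurrent solutions for lattice stochastic differential equations with L\'evy noise: the critical decay of interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bounded solution of a semilinear stochastic differential equation with L\'evy noise is known to inherit the recurrence of the coefficients when their Lipschitz constant is small. We determine when inheritance holds without any smallness for autonomous pure jump equations on $\Z$ with finitely many states per site, that is, for one-dimensional interacting particle systems. Suppose that the influence of site $y$ on the jump rates at site $x$ is $O(|x-y|^{-\alpha})$. If $\alpha\ge3$, then every solution defined on the whole time axis is stationary in distribution, and every limit law is invariant. For every $\alpha<3$ we construct equations with non-stationary periodic and quasi-periodic solutions in distribution. Previously the first conclusion was known for exponential decay, while periodic solutions had been built from interactions with $\alpha<2$.
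\end{abstract}
\maketitle

\section{Introduction}

A classical problem in the theory of differential equations is to decide whether bounded solutions recur in the same way as the coefficients. For stochastic differential equations (SDEs) recurrence is understood in distribution. Periodic and almost periodic solutions were studied by Da Prato and Tudor \cite{DT}, Arnold and Tudor \cite{AT} and Liu and Wang \cite{LW}, among many others. Cheban and Liu \cite{CL} treated all the usual types of Poisson stability at once for Gaussian noise. X.~Liu and Z.~Liu \cite{LL} did so for the equation
\begin{align}\label{general}
{\rm d}Y(t)=&(AY(t)+f(t,Y(t))){\rm d}t+g(t,Y(t)){\rm d}W(t)\\
&+\int_{|z|_U<1}F(t,Y(t-),z)\widetilde N({\rm d}t,{\rm d}z)+\int_{|z|_U\ge1}G(t,Y(t-),z)N({\rm d}t,{\rm d}z),\nonumber
\end{align}
driven by infinite dimensional L\'evy noise. They showed that if the Lipschitz constant is small compared with the decay rate of the semigroup, then there is exactly one bounded solution, and it has the character of recurrence of the coefficients. For several classes of equations smallness has since been replaced by Lyapunov and mixing conditions; see Feng, Qu and Zhao \cite{FQZ}, Liu and Lu \cite{LLu} and Lu and Zhao \cite{LZ}. In these works too, inheritance goes together with uniqueness.

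It is natural to ask what happens when uniqueness fails. Can jumps alone create a recurrence which the coefficients do not have? The first case to settle is that of stationary coefficients. A drift may of course have a limit cycle, so the question concerns pure jump equations
\begin{equation}\label{SDE}
{\rm d}Y(t)=\int F(Y(t-),z)N({\rm d}t,{\rm d}z).
\end{equation}
We take $Y=(Y_x)_{x\in\Z}$ with finitely many values for each coordinate, so that \eqref{SDE} is an interacting particle system \cite{Lig}. Suppose that the influence of $Y_y$ on the jump rates of $Y_x$ is $O(|x-y|^{-\alpha})$. For every $\alpha>1$, equation \eqref{SDE} is then of the form \eqref{general} with globally Lipschitz coefficients, and all its solutions are bounded.

Let us recall what is known. With finitely many coordinates, \eqref{SDE} is a finite Markov chain, and all solutions defined on $\R$ are stationary. Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV} proved that all limit laws are invariant for finite range systems on $\Z$. Jahnel and K\"oppl \cite{JK26} recently extended this to exponentially decaying interactions; for reversible systems see \cite{JK23}. In the opposite direction, Jahnel and K\"ulske \cite{JKu} found periodic laws in dimension at least three. Jahnel and K\"oppl \cite{JK24} then found them on $\Z$, starting from the ordered phase of the XY chain with couplings $|x-y|^{-\alpha}$, $1<\alpha<2$. To our knowledge, the whole range between $\alpha=2$ and exponential decay was open.

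In this paper we close the gap. The critical exponent is not the value $2$ suggested by the XY chain, but
\[
\alpha=3.
\]
For $\alpha\ge3$, endpoint included, every solution on $\R$ is stationary in distribution, however large the Lipschitz constant is (Theorem \ref{thmone}). For every $\alpha<3$ there is an autonomous equation with a non-stationary periodic solution (Theorem \ref{thmtwo}). It can be chosen with two states and strictly positive rates. Alternatively, the equation and the periodic law can both be chosen translation invariant.

The exponent $3$ arises as follows. A block of $L$ sites contains enough Poisson events to keep time for a duration of order $L$, provided that its parts can be compared in a much shorter time. In time $n$ a record can be copied to $n$ neighbouring sites, and a message can be collected from any of $n$ neighbouring sites. The number of contacts during time $n$ between two such groups at distance $L$ is of order $n^3L^{-\alpha}$. Hence $n=L^{\alpha/3}$ suffices, and this is much smaller than $L$ exactly when $\alpha<3$.

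Several ingredients come from elsewhere. The same exponent separates linear from superlinear growth of one-dimensional epidemics, as shown by Mollison \cite{Mol} and Chatterjee and Dey \cite{CD}. The proof of Theorem \ref{thmone} combines the comparison of times $t$ and $t+\tau$ from \cite{Mou,RV} with a Kalikow-type decomposition \cite{GGLO}. The endpoint is reached by conditioning on the random region of dependence. The hierarchy in Theorem \ref{thmtwo} is in the spirit of G\'acs \cite{Gacs}, of multiscale group synchronization \cite{AMMSS}, and of the ensemble time scales of metrology. Computing a quantity while reading each variable with small probability is the idea of low revealment \cite{SS}.

The paper is arranged as follows. Section 2 describes the equations and collects two inequalities. Section 3 treats $\alpha\ge3$. In Section 4 we build finite systems that keep time, and in Section 5 we join them to obtain periodic solutions for $\alpha<3$. Section 6 contains two examples.

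\section{Preliminaries}

\subsection{Lattice equations with L\'evy noise}
Let $S$ be a finite alphabet, identified with $\{0,\dots,|S|-1\}$, and let $\mathcal X=S^\Z$ carry the product topology. For $x\in\Z$ and $a\in S$, let $c_x(\cdot,a):\mathcal X\to[0,\infty)$ be continuous. It is the rate at which coordinate $x$ is set to $a$. Given $\alpha>1$, we impose the following conditions for some constant $A_0$.
\begin{enumerate}
\item[(C1)] $\sum_ac_x(\eta,a)\le A_0$ for all $x$ and $\eta$.
\item[(C2$_\alpha$)] $\sum_a|c_x(\eta,a)-c_x(\zeta,a)|\le A_0|x-y|^{-\alpha}$ whenever $\eta$ and $\zeta$ differ only at one site $y\ne x$.
\end{enumerate}
Let $N$ be a Poisson random measure with marks $z=(x,a,u)\in\Z\times S\times[0,A_0]$. Its intensity $\nu$ is counting measure in $(x,a)$ times Lebesgue measure in $u$. We consider \eqref{SDE} with
\[
F(\eta,(x,a,u))=(a-\eta_x)\,\mathbf 1_{\{u<c_x(\eta,a)\}}\,e_x,
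\]
where $e_x$ is the $x$-th coordinate vector. Its transition semigroup $P_t$ has generator
\[
\mathscr L\varphi(\eta)=\sum_{x,a}c_x(\eta,a)\big(\varphi(\eta+(a-\eta_x)e_x)-\varphi(\eta)\big).
\]
We use the following facts from \cite[Theorem I.3.9 and Corollary I.3.14]{Lig}. The semigroup is Feller. It is the limit of the semigroups in which only the sites of $[-n,n]$ may jump. If $\Delta_\varphi(x)$ is the oscillation of $\varphi\in C(\mathcal X)$ in coordinate $x$ and $\sum_x\Delta_\varphi(x)<\infty$, then $\varphi$ is in the domain of $\mathscr L$ and
\begin{equation}\label{osc}
\sum_x\Delta_{P_t\varphi}(x)\le {\rm e}^{Ct}\sum_x\Delta_\varphi(x).
\end{equation}
A function is called {\em local} if it depends on finitely many coordinates.

\begin{remark}\rm
Equation \eqref{SDE} belongs to the class \eqref{general}. The injective map
\[
(x,a,u)\mapsto 2^{-|x|}\frac{1+u}{2+A_0}\,e_{x,a}\in U:=\ell^2(\Z\times S)
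\]
turns $N$ into the jump measure of a $U$-valued L\'evy process with jumps of norm less than $1$. Let $\mathbb H$ be the $\ell^2$ space on $\Z$ with weights $\varpi_x=(1+|x|)^{-\alpha}$. Then $\mathcal X$ is a compact subset of $\mathbb H$, and $\sum_x\varpi_x\varpi_{x-y}\le C\varpi_y$. Hence for $\eta,\zeta\in\mathcal X$
\[
\int|F(\eta,z)-F(\zeta,z)|_{\mathbb H}^2\,\nu({\rm d}z)
\le C\sum_{x,y}\varpi_x\varpi_{x-y}\mathbf 1_{\{\eta_y\ne\zeta_y\}}\le C|\eta-\zeta|_{\mathbb H}^2.
\]
By the Cauchy-Schwarz inequality in each coordinate, $f(\eta):=\eta+\int F(\eta,z)\nu({\rm d}z)$ is Lipschitz too. Kirszbraun's theorem extends $f$ and $F$ to $\mathbb H$. We obtain \eqref{general} with $A=-I$ and $g=G=0$, and conditions (E1), (E2) of \cite{LL} hold.
\end{remark}

\subsection{Recurrence in distribution}
\begin{definition}\rm
An {\em entire solution} of \eqref{SDE} is an $\mathcal X$-valued solution defined for all $t\in\R$ and adapted to a filtration with respect to which $N$ is a Poisson random measure. It is {\em stationary} (respectively, {\em periodic}, {\em quasi-periodic}) {\em in distribution} if its law $\mu_t$ at time $t$ is a constant (respectively, periodic, quasi-periodic) function of $t$ for the weak topology.
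\end{definition}

The filtration may be larger than that of the noise. The laws of an entire solution satisfy $\mu_sP_{t-s}=\mu_t$ for $s\le t$. Conversely, by Kolmogorov's extension theorem, every such family of laws comes from an entire solution. Since the coefficients do not depend on time, a solution is compatible in distribution in the sense of \cite{LL} if and only if it is stationary in distribution.

\subsection{Two inequalities}
A bar denotes the arithmetic mean over the index $b$, and $\|\cdot\|_p$ is the $\mathcal L^p$ norm of a random variable. Let $p\ge2$ and let $\varepsilon_1,\dots,\varepsilon_j$ be independent and identically distributed. Rosenthal's inequalities \cite{Ros} state that, with $C$ depending only on $p$,
\begin{align}
\|\bar\varepsilon\|_p&\le C\big(j^{-1/2}\|\varepsilon_1\|_2+j^{1/p-1}\|\varepsilon_1\|_p\big)&&\text{if }\E\varepsilon_1=0,\label{ros1}\\
\|\bar\varepsilon\|_p&\le C\big(\E\varepsilon_1+j^{1/p-1}\|\varepsilon_1\|_p\big)&&\text{if }\varepsilon_1\ge0.\label{ros2}
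\end{align}

Let $\T=\R/\Z$. We write $|\cdot|_\T$ for the distance to $0$ in $\T$ and $\equiv$ for equality modulo $1$. Let $\mathbb G=Q^{-1}\Z/\Z$ with $Q\in\mathbb N$. The {\em circular mean} of $y\in\mathbb G^j$ is
\[
M(y)=y_1+\Big[\frac1{2\pi}\arg\sum_{b=1}^j{\rm e}^{2\pi i(y_b-y_1)}\Big]\in\mathbb G.
\]
Here $\arg0=0$, and the bracket is rounding to a nearest point of $\mathbb G$ with a fixed rule for ties. Clearly
\begin{equation}\label{equiv}
M(y_1+a,\dots,y_j+a)=M(y)+a\qquad(a\in\mathbb G).
\end{equation}

\begin{lemma}\label{mean}
Let $y$ be a random element of $\mathbb G^j$ with $y_b\equiv a+\varepsilon_b$, where $a\in\R$ and the real variables $\varepsilon_b$ are independent and identically distributed with $\|\varepsilon_1\|_p\le\beta$. Define $r\in(-\frac12,\frac12]$ by $M(y)\equiv a+\bar\varepsilon+r$. Then
\[
\|r\|_p\le C\big(\beta^2+j^{1/p-1}\beta\big)+Q^{-1}.
\]
\end{lemma}

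\begin{proof}
Put $\psi(\varepsilon)=\min\{\varepsilon^2,|\varepsilon|\}$ and $\Psi=j^{-1}\sum_b\psi(\varepsilon_b)$. By \eqref{ros2} it suffices to show that $|r|\le C\Psi+Q^{-1}$. This is trivial if $\Psi>1/200$. Otherwise $|\bar\varepsilon|\le\sqrt\Psi+\Psi\le2\sqrt\Psi$. Since $|{\rm e}^{2\pi i\varepsilon}-1-2\pi i\varepsilon|\le20\psi(\varepsilon)$, we get
\[
\Big|j^{-1}\sum_b{\rm e}^{2\pi i\varepsilon_b}-{\rm e}^{2\pi i\bar\varepsilon}\Big|\le20\Psi+20\bar\varepsilon^2\le100\Psi\le\frac12 .
\]
So the arguments of these two numbers differ by at most $C\Psi$.
\end{proof}

\section{Equations with $\alpha\ge3$}

\begin{theorem}\label{thmone}
Consider \eqref{SDE}. Assume that {\rm(C1)} and {\rm(C2$_\alpha$)} hold with $\alpha\ge3$. Then for every $\varphi\in C(\mathcal X)$ and $\tau>0$
\begin{equation}\label{shift}
\lim_{t\to\infty}\ \sup_{\eta\in\mathcal X}|P_{t+\tau}\varphi(\eta)-P_t\varphi(\eta)|=0.
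\end{equation}
Consequently, every entire solution is stationary in distribution.
\end{theorem}

\begin{proof}
We may assume that $\alpha=3$, that $|\varphi|\le1$, and that $\varphi$ depends only on the sites of $[-l_0,l_0]$ for an integer $l_0\ge3$.

{\bf Step 1. Backward exploration.}
Let $c^r_x(\eta,a)$ be the minimum of $c_x(\zeta,a)$ over all $\zeta$ that agree with $\eta$ on $[x-r,x+r]$. Put $d^0_x=c^0_x$ and $d^r_x=c^r_x-c^{r-1}_x$ for $r\ge1$. Then $d^r_x\ge0$ depends only on $[x-r,x+r]$, and $\sum_rd^r_x=c_x$ by continuity. By (C1) and (C2$_3$),
\[
\sum_ad^r_x(\eta,a)\le w_r:=2|S|A_0\max\{r,1\}^{-3}.
\]
Let $w=\sum_rw_r$. We realize the dynamics by Poisson marks of rate $w$ at each site. A mark at $x$ carries a range $r$, chosen with probability $w_r/w$, and a uniform variable. The latter is used to set $\eta_x$ to $a$ with probability $d^r_x(\eta,a)/w_r$, and to do nothing with the remaining probability.

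Go backward from time $0$ until the first mark located in $[-l_0,l_0]$. Let $\mathfrak m_1$ consist of its site $x$, its range $r$ and its uniform variable, and put $l_1=\max\{l_0,|x|+r\}$. Continue backward until the next mark in $[-l_1,l_1]$, and so on. This gives a sequence $\mathfrak m=(\mathfrak m_n)_{n\ge1}$. Given $\mathfrak m_1,\dots,\mathfrak m_n$, the site of $\mathfrak m_{n+1}$ is uniform on $[-l_n,l_n]$ and its range is independent of the site. Given the whole of $\mathfrak m$, the waiting times are independent exponential variables with rates $\lambda_n=w(2l_n+1)$, $n\ge0$.

{\bf Step 2. Almost surely $\sum_nl_n^{-2}=\infty$.}
The range satisfies $\E(r-i)^+\le C/(1+i)$ for $i\ge0$. Averaging over the site gives
\[
\E\big[l_{n+1}-l_n\,\big|\,\mathfrak m_1,\dots,\mathfrak m_n\big]\le\frac{C\log l_n}{l_n}.
\]
The function $\log\log l$ is positive and concave for $l\ge3$, with derivative $(l\log l)^{-1}$. Therefore
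\[
\log\log l_n-C\sum_{i<n}l_i^{-2}
\]
is a supermartingale. If we stop it when the sum exceeds a given number, it is bounded below and hence converges. So $(l_n)$ is almost surely bounded on the event $\sum_nl_n^{-2}<\infty$. This is possible only if the event has probability zero.

{\bf Step 3. Comparison of $t$ and $t+\tau$.}
By Step 2, $\sum_n\lambda_n^{-1}=\infty$. Hence the number $\kappa(t)$ of explored marks in $[-t,0]$ is finite. Let $\varphi_n(\eta)$ be the value of $\varphi$ after $\mathfrak m_n,\dots,\mathfrak m_1$ have been applied to $\eta$ in this order. The other marks do not affect the value of $\varphi$ at time $0$. Finite volume approximation thus gives $P_t\varphi(\eta)=\E\varphi_{\kappa(t)}(\eta)$.

Fix $n\ge2$. Let $Z_n$ be the sum of the first $n$ waiting times and $q_n$ its conditional density given $\mathfrak m$. On $\{Z_n\le t\}$ we have $\kappa(t)=n+\kappa'(t-Z_n)$, where the counting process $\kappa'$ is conditionally independent of $Z_n$. It follows that
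\[
|P_{t+\tau}\varphi(\eta)-P_t\varphi(\eta)|\le2\mathbf P(Z_n>t)+\E\int_\R|q_n(v+\tau)-q_n(v)|\,{\rm d}v .
\]
A convolution of exponential densities is log-concave, hence unimodal. So the last integral is at most $\min\{2,\,2\tau\sup q_n\}$. By Fourier inversion,
\[
\sup q_n\le\frac1{2\pi}\int_\R\prod_{i<n}\Big(1+\frac{\theta^2}{\lambda_i^2}\Big)^{-1/2}{\rm d}\theta .
\]
By Step 2 the integrand decreases to $0$ for $\theta\ne0$, and the product of its first two factors is integrable. Thus $\sup q_n\to0$ almost surely. Letting first $t\to\infty$ and then $n\to\infty$, we obtain \eqref{shift}.

Finally, if $\mu_s$ are the laws of an entire solution, then
\[
\mu_{s+\tau}(\varphi)-\mu_s(\varphi)=\mu_{s-t}(P_{t+\tau}\varphi-P_t\varphi)\to0\qquad(t\to\infty).\qedhere
\]
\end{proof}

\begin{coro}\label{stable}
Under the conditions of Theorem {\rm\ref{thmone}}, for every initial law $\mu$ all limit points of $\mu P_t$ as $t\to\infty$ are invariant. If the invariant law is unique, then every solution converges to it in distribution.
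\end{coro}

\begin{proof}
This follows from \eqref{shift}, the Feller property and the compactness of $\mathcal X$.
\end{proof}

\begin{remark}\rm
In \cite{JK26} a jump may rewrite a set of sites of bounded diameter. The proof above covers this case: one only has to add that diameter to $l_0$ and to every range.
\end{remark}

\section{Finite systems that keep time}

\subsection{Networks and parameters}
It is convenient to work first with {\em cells}, each of which has its own finite alphabet. An {\em operation} rewrites one cell. It is performed at the times of its own Poisson process, each time with an independent random {\em seed}. The new value is a function of the seed and of the cells that are read, and the set of these cells depends only on the seed. The times and the seeds together are called the {\em marks}.

Fix $\alpha\in(1,3)$ and $p\ge4$ with $\alpha/3<1-1/p$. From now on $C$ denotes constants that depend only on $p$. We shall choose a large integer $J\ge4$, then a large integer $m$, and then a small $\delta>0$. Put $R=\lceil m^{\alpha/3}\rceil$ and
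\[
n_k=R^k,\qquad T_k=(8R)^k,\qquad \delta_k=\frac{\delta}{(k+1)^2},\qquad \mathbb G_k=Q_k^{-1}\Z/\Z,
\]
where $Q_k$ is the least power of two with $Q_k\ge\delta_k^{-3}$. Note that $\mathbb G_k\subset\mathbb G_{k+1}$. As $m\to\infty$ we have $Rm^{1/p-1}\to0$. We always take $m$ so large that
\begin{equation}\label{mlarge}
JR\le m,\qquad(4m)^{1/(8R)}\le2 .
\end{equation}

\subsection{Relays}
A {\em relay of order $k$} is a row of $2n$ cells, where $n=n_k$. Each of the cells $1,\dots,n$ is either empty or holds a {\em message}. Cell $n+1$ is the {\em register}, and the cells $n+1,\dots,2n$ are its {\em copies}.

Each of the cells $1,\dots,n$ takes a {\em sample} at rate $(nT_k)^{-1}$. This means that it is filled with a message computed from the current state of other devices. Moreover, for $1\le i<2n$ the edge $(i,i+1)$ rings at rate $8^{-k}=n/T_k$, with the following effect.
\begin{enumerate}
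\item If $i<n$ and cell $i$ holds a message, the message moves to cell $i+1$ and replaces whatever is there.
\item If $i=n$ and cell $n$ holds a message, the message is removed, and the register is replaced by a given function of its old value and the message. This is a {\em delivery}.
\item If $i>n$, cell $i+1$ takes the value of cell $i$.
\end{enumerate}
Each of these moves can be made by rewriting one cell. For $i\le n$ we store an extra bit in cell $i$ and another in cell $i+1$, and we regard cell $i$ as full exactly when these two bits differ. Then cell $i+1$ can empty cell $i$ and fill itself. For this it reads only itself and its two neighbours.

The motion of the messages does not depend on their contents. By the {\em schedule} we mean the list of which sample is delivered at which time, and of which delivery is shown by each copy at each time.

Let $\sigma(t)$ be the largest $s$ such that the $2n-1$ edges ring in increasing order during $[s,t)$. Put $t_1=\sigma(t)$ and $t_2=\sigma(t_1)$. Let $t_3$ be the time of the last sample before $t_2$, and put $t_4=\sigma(t_3)$ and $h(t)=t-t_4$. The last delivery before $t_1$ and all later deliveries are called {\em recent at $t$}.

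\begin{lemma}\label{relay}
We have $\E{\rm e}^{h(t)/(50T_k)}\le2$. If the relay follows its rules from time $t-h(t)$ on, starting from any state, then the following statements hold.
\begin{enumerate}
\item From time $t$ on, every copy shows the result of a delivery that is recent at $t$.
\item Every such delivery carries a sample taken after $t-h(t)$.
\item This part of the schedule is determined by the ring times and sample times in $[t-h(t),\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the strong Markov property in reversed time, $h(t)$ is a sum of independent exponential variables. There are $3(2n-1)$ of mean $T_k/n$ and one of mean $T_k$. Since $(1-v)^{-1}\le{\rm e}^{2v}$ for $0\le v\le\frac12$, the exponential moment is at most ${\rm e}^{14/50}<2$.

Consider the ordered rings in $[t_4,t_3)$. For $i\le n$, cell $i$ is empty just after the $i$-th of them, and the cells $1,\dots,i$ evolve without regard to the later ones. By induction, from that moment on these cells contain only samples taken after $t_4$, in positions determined by the marks from $t_4$ on. In particular, this holds for all $n$ cells from time $t_3$ on.

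At time $t_3$ some cell is full. A full cell stays full until it fills the next cell or makes a delivery. Hence the ordered rings in $[t_2,t_1)$ force a delivery between $t_3$ and $t_1$. So all recent deliveries occur after $t_3$, which proves (2). Finally, the ordered rings in $[t_1,t)$ ensure that from time $t$ on every copy holds a value which the register had at some time not earlier than $t_1$. This time is determined by the rings. This proves (1) and (3).
\end{proof}

In particular, the ring times and sample times determine a schedule on the whole time axis.

\subsection{Clocks}
A {\em clock of level $k$} is a finite network together with a rule for {\em reading} it. The reading $X(t,u)\in\mathbb G_k$ is a function of the state at time $t$ and of a seed $u$. A reading does not change the state.

A clock of level $0$ is one cell with values in $\mathbb G_0$ which adds $Q_0^{-1}$ to itself at rate $Q_0$. Its reading is its value.

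A clock of level $k+1$ consists of $m$ independent clocks of level $k$, called its {\em parts}, and of one relay of order $k$. In the following rules $M$ is the circular mean in $\mathbb G_{k+1}$.
\begin{enumerate}
\item A sample is the vector $X=(X^1,\dots,X^m)$ of simultaneous readings of all the parts, with independent seeds.
\item The register holds a vector $O\in\mathbb G_{k+1}^m$. The delivery of $X$ replaces $O^b$ by $M(O+X)-X^b$ for every $b$.
\item To read the clock, choose uniformly a copy $O$ of the register and a set $I$ of $J$ parts. Take readings $X^b$ of these parts with independent seeds, and return $M\big((O^b+X^b)_{b\in I}\big)$.
\end{enumerate}
By induction and \eqref{mlarge},
\begin{equation}\label{reveal}
\mathbf P(\text{a reading of a clock of level $k$ uses a given cell})\le R^{1-k}.
\end{equation}
Indeed, at level $k+1$ this probability is at most $\max\{(J/m)R^{1-k},\,n_k^{-1}\}=R^{-k}$.

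The next result says that a clock of level $k$ measures durations up to $T_k$, modulo its period, with an error of order $\delta_k$. In all expectations the seed $u$ is random and independent of the marks.

\begin{prop}\label{clock}
One can choose $J$ and $m$ so that the following holds for all sufficiently small $\delta$. There are numbers $\omega_k$ with $\omega_0=1$ and $|\omega_{k+1}-\omega_k|\le\delta_k/T_{k+1}$. For every $k$ there are real variables $D(t)$, $B(t,u)$ and $\ell(t)\ge0$, which are functions of the marks of a clock of level $k$, with these properties.
\begin{enumerate}
\item[(a)] For $s\le t$, the variables $D(t)-D(s)$, $B(t,u)$ and $\ell(t)$ involve only marks up to time $t$, and they commute with time shifts of the marks. The first two have mean zero.
\item[(b)] $\|D(t)-D(s)\|_p\le\delta_k$ for $|t-s|\le T_k$, and $\|B(t,u)\|_p\le\delta_k$.
\item[(c)] $\E{\rm e}^{\ell(t)/(50T_k)}\le2$. For $v\ge0$, the marks in $[t-v,\infty)$ determine the event $\{\ell(t)\le v\}$. On this event they determine $D(t')-D(t)$ and $B(t',\cdot)$ for all $t'\ge t$.
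\item[(d)] Suppose that the clock follows its rules during $[t-\ell(t),t'']$, starting from any state. Then there is $\gamma\in\T$ such that
\[
X(t',u)\equiv\gamma+\omega_kt'+D(t')+B(t',u)\qquad\text{for all $t'\in[t,t'']$ and all $u$.}
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $k=0$ let $D$ be the compensated Poisson process of the cell divided by $Q_0$, and let $B=\ell=0$. For $|t-s|\le1$ we have $\|D(t)-D(s)\|_p\le CQ_0^{-1/2}\le\delta$ if $\delta$ is small.

Assume the statement at level $k$, and write $T=T_k$. Let $D_b,B_b,\ell_b$ be the variables of the $b$-th part. We construct the variables $D^+,B^+,\ell^+$ of level $k+1$.

{\bf Step 1. The remainders.}
Number the deliveries of the schedule by $i\in\Z$ in their order. Let $s_i$ be the time and $(u_i^b)_b$ the seeds of the sample carried by delivery $i$. The sequence $(s_i)$ need not be increasing. Put
\[
\xi_i^b=D_b(s_i)+B_b(s_i,u_i^b),\qquad y_i^b\equiv\omega_k(s_i-s_{i-1})+\xi_i^b-\xi_{i-1}^b .
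\]
By (d), $y_i^b$ is a difference of two readings, so it lies in $\mathbb G_k$. Define $r_i\in(-\frac12,\frac12]$ by
\begin{equation}\label{ri}
M(y_i)\equiv\omega_k(s_i-s_{i-1})+\bar\xi_i-\bar\xi_{i-1}+r_i .
\end{equation}
Let $\Phi(t)$ be the step function with $\Phi(0)=0$ that jumps by $r_i$ at the time of delivery $i$. Let $\Phi_i$ be its value just after this jump.

Condition on the ring times and sample times of the relay. They are independent of the seeds and of the marks of the parts. The variables $\xi_i^b-\xi_{i-1}^b$, $1\le b\le m$, are then independent and identically distributed. By (b), their $\mathcal L^p$ norm is at most $\delta_k(3+|s_i-s_{i-1}|/T)$. By Lemma \ref{mean}, the conditional $\mathcal L^p$ norm of $r_i$ is at most
\[
C\delta_k\big(\delta+m^{1/p-1}\big)\big(1+|s_i-s_{i-1}|/T\big)^2 .
\]

Let $V(t)$ be the sum of $|r_i|$ over the deliveries in $[\sigma(t),t+T]$. For such $i$, both $i$ and $i-1$ are recent at $t$. So $s_i$ and $s_{i-1}$ lie in $[t-h(t),t+T]$, and the number of terms is at most the number $\Pi$ of samples in this interval. Samples occur at total rate $1/T$, and $h(t)/T$ has an exponential tail. Splitting according to the integer part of $h(t)/T$ and using the Cauchy-Schwarz inequality, we get $\|\Pi\,(2+h(t)/T)^2\|_p\le C$. Minkowski's inequality for the conditional norms now gives
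\begin{equation}\label{V}
\|V(t)\|_p\le C\delta_k\big(\delta+m^{1/p-1}\big).
\end{equation}
Since $T_{k+1}=8RT$, it follows that
\begin{equation}\label{Phi}
\|\Phi(t)-\Phi(s)\|_p\le C\delta_kR\big(\delta+m^{1/p-1}\big)\qquad(|t-s|\le T_{k+1}).
\end{equation}
The increments of $\Phi$ are stationary, so their mean is linear in $t-s$. We define $\omega_{k+1}$ by
\[
\E(\Phi(t)-\Phi(s))=(\omega_{k+1}-\omega_k)(t-s).
\]

{\bf Step 2. Definition of $D^+$, $B^+$ and $\ell^+$.}
A seed $u$ of level $k+1$ consists of a copy, a set $I$ and seeds $u^b$ for $b\in I$. Let $i$ be the delivery shown by this copy at time $t$. Put
\[
\varepsilon^b=D_b(t)+B_b(t,u^b)-\xi_i^b,\qquad \bar\varepsilon_I=J^{-1}\sum_{b\in I}\varepsilon^b,
\]
and define $r\in(-\frac12,\frac12]$ by
\begin{equation}\label{r}
M\big((\omega_k(t-s_i)+\varepsilon^b)_{b\in I}\big)\equiv\omega_k(t-s_i)+\bar\varepsilon_I+r .
\end{equation}
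Set
\begin{align*}
B^*(t,u)&=\big(\Phi_i-\Phi(t)\big)+\big(\bar\xi_i-\bar D(t)\big)+\bar\varepsilon_I+r,\qquad B^+=B^*-\E B^*,\\
D^+(t)&=\bar D(t)+\Phi(t)-(\omega_{k+1}-\omega_k)t,\\
\ell^+(t)&=h(t)+\max_b\ell_b(t-h(t)).
\end{align*}
The mean $\E B^*$ is finite by Step 4 below, and it does not depend on $t$. Property (a) holds by construction.

{\bf Step 3. Properties (c) and (d).}
By independence, $\E{\rm e}^{\ell^+(t)/(50T)}\le4m$. Jensen's inequality and \eqref{mlarge} give the bound in (c). For $t'\ge t$, the variables $D^+(t')-D^+(t)$ and $B^+(t',u)$ involve only deliveries that are recent at $t$. They involve only increments of $D_b$ and values of $B_b$ from time $t-h(t)$ on. So the rest of (c) follows from Lemma \ref{relay} and from (c) for the parts.

Suppose that the clock follows its rules from time $t-\ell^+(t)$ on. Then (d) applies to each part from time $t-h(t)$ on. Let $X_i$ be the message of a recent delivery $i$. After this delivery the register equals $(\Theta_i-X_i^b)_b$ for some $\Theta_i\in\mathbb G_{k+1}$. If $i-1$ is also recent, then $X_i-X_{i-1}=y_i$, and \eqref{equiv} gives $\Theta_i=\Theta_{i-1}+M(y_i)$. By \eqref{ri} there is a constant $\gamma$ such that
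\[
\Theta_i\equiv\gamma+\omega_ks_i+\bar\xi_i+\Phi_i\qquad\text{for all recent }i .
\]
By \eqref{equiv} and \eqref{r}, a reading at time $t'\ge t$ therefore equals
\[
\Theta_i+\omega_k(t'-s_i)+\bar\varepsilon_I+r\equiv\gamma+\omega_{k+1}t'+D^+(t')+B^*(t',u).
\]
This is (d), with the constant $\gamma+\E B^*$.

{\bf Step 4. Property (b).}
First, $|\Phi_i-\Phi(t)|\le V(t)$. Next, condition on the ring times, the sample times, the chosen copy and $I$. Then $\bar\xi_i-\bar D(t)$ and $\bar\varepsilon_I$ are means of $m$ and of $J$ independent, identically distributed, centred variables. Their terms have $\mathcal L^p$ norm at most $\delta_k(3+h(t)/T)$. We apply \eqref{ros1} to these means and Lemma \ref{mean} to $r$. Together with \eqref{V} this gives
\begin{equation}\label{Bplus}
\|B^+(t,u)\|_p\le C\delta_k\big(J^{-1/2}+\delta\big).
\end{equation}

To estimate $\bar D$, put $H_j=D_1((j+1)T)-D_1(jT)$. For $j\ge2$ let $\mathcal A_j=\{\ell_1(jT)\le(j-1)T\}$. By (a) and (c), $H_j\mathbf 1_{\mathcal A_j}$ is independent of the centred variable $H_0$. As $p\ge4$,
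\[
|\E H_0H_j|=|\E H_0H_j\mathbf 1_{\mathcal A_j^c}|\le\delta_k^2\,\mathbf P(\mathcal A_j^c)^{1/2}\le2\delta_k^2{\rm e}^{-(j-1)/100}.
\]
Hence for $|t-s|\le8RT$
\[
\|D_1(t)-D_1(s)\|_2\le C\delta_k\sqrt R,\qquad\|D_1(t)-D_1(s)\|_p\le8R\delta_k ,
\]
where the second bound is the triangle inequality. From \eqref{ros1} and \eqref{Phi} we obtain, for $|t-s|\le T_{k+1}$,
\begin{equation}\label{Dplus}
\|D^+(t)-D^+(s)\|_p+|\omega_{k+1}-\omega_k|T_{k+1}\le C\delta_k\Big(\sqrt{R/m}+Rm^{1/p-1}+R\delta\Big).
\end{equation}
The constants depend only on $p$. We choose $J$ large, then $m$ large, and then $\delta$ small, so that the right sides of \eqref{Bplus} and \eqref{Dplus} are at most $\delta_k/4\le\delta_{k+1}$. These choices do not depend on $k$, and the induction is closed.
\end{proof}

By Proposition \ref{clock} the limit $\omega=\lim_k\omega_k$ exists, and
\begin{equation}\label{omega}
|\omega-\omega_k|\le\delta_k/T_k,\qquad\omega\ge1-\delta>0 .
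\end{equation}

\section{Equations with $\alpha<3$}

\begin{theorem}\label{thmtwo}
Let $1<\alpha<3$ and $\tau>0$. There is an equation \eqref{SDE} satisfying {\rm(C1)} and {\rm(C2$_\alpha$)} which has an entire solution that is periodic in distribution with minimal period $\tau$. Moreover, either one of the following additional properties can be achieved.
\begin{enumerate}
\item[(i)] $S=\{0,1\}$, and $c_x(\eta,1-\eta_x)>0$ for all $x$ and $\eta$.
\item[(ii)] $|S|=5$, the rates are translation invariant, and so is the law of the solution at each time.
\end{enumerate}
\end{theorem}

\begin{proof}
Multiplying all rates by a constant rescales time, so it suffices to obtain the minimal period $1/\omega$. Steps 1--4 prove (i), and Step 5 proves (ii). Constants $C'$ may depend on $\alpha,p,J,m,\delta$, but not on $k$ or on the sites.

{\bf Step 1. An infinite network.}
Take disjoint clocks $\mathcal C_0,\mathcal C_1,\dots$, where $\mathcal C_k$ has level $k$. Attach to $\mathcal C_k$ a new relay of order $k$, its {\em locking relay}. Its messages and its register take values in $\mathbb G_k$, and a delivery replaces the register by the message.

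The {\em corrected reading} $\widehat X_k$ is a reading $X_k$ of $\mathcal C_k$ plus the value of a uniformly chosen copy in the locking relay. A sample of this relay at time $s$ is
\begin{equation}\label{lock}
\big[\widehat X_{k+1}(s)\big]-X_k(s),
\end{equation}
where the bracket denotes rounding to $\mathbb G_k$ and all seeds are independent. Since $n_0=1$, the corrected reading $\widehat X_0$ needs no seed. It is a function of two cells.

{\bf Step 2. Realization on $\Z$.}
The size of every alphabet is a power of two. We identify it with an additive group $\Z_2^j$ and use the syndrome map of the Hamming code. Thus a cell is represented by consecutive sites with values in $\{0,1\}$, one for each nonzero $v\in\Z_2^j$. The value of the cell is the sum of those $v$ whose site is in state $1$. An operation which changes the value by $v$ is carried out by flipping the single site $v$.

Since $Q_k$ grows polynomially in $k$, a cell of a relay of order $k$ occupies at most $4Q_{k+1}^m\le C'2^k$ sites. A clock of level $k+1$ is laid out as its $m$ parts followed by the cells of its relay in their order. Its length $L_{k+1}$ satisfies
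\[
L_{k+1}\le mL_k+C'(2R)^k .
\]
As $4R\le m$, we get $L_k\le C'm^k$. Call $\mathcal C_k$ together with its locking relay the $k$-th {\em block}. We place the blocks one after another, alternately on the right and on the left, so that they fill $\Z$. The blocks $0,\dots,k+1$ then occupy an interval of length at most $C'm^k$. Finally, every site of the $k$-th block also flips spontaneously at a constant rate $\epsilon_k\in(0,1]$, to be chosen in Step 3.

All flip rates are now positive local functions, and (C1) holds. Let us check (C2$_\alpha$). A clock of level $0$ reads only itself. So let $x$ belong to a relay of order $k$. Flipping a site $y$ changes the rate at $x$ by at most the total rate of those operations of the cell of $x$ that read the cell of $y$. There are two cases.

If $y$ is in the same cell or in a neighbouring cell of the relay, then $|x-y|\le C'2^k$. The rate in question is at most $2\cdot8^{-k}\le C'|x-y|^{-3}$.

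Otherwise $y$ can be read only by a sample, and then $|x-y|\le C'm^k$. By \eqref{reveal}, and because a copy of the next locking relay is chosen with probability $R^{-k-1}$, the rate is at most
\begin{equation}\label{three}
\frac{R^{1-k}}{n_kT_k}\le R^{1-3k}\le R\,m^{-\alpha k}\le C'|x-y|^{-\alpha}.
\end{equation}
This proves (C2$_\alpha$).

{\bf Step 3. A uniform estimate for truncated networks.}
Keep only the blocks $0,\dots,K$, and replace $\widehat X_{K+1}(s)$ in \eqref{lock} by $\omega s$ modulo $1$. This is a finite Markov chain whose rates have period $1/\omega$. Its transition matrix over one period has an invariant probability vector. Hence the chain has a version on the whole time axis whose law $\mu^K_t$ has period $1/\omega$. For this version put
\[
a_k=\sup_{t\in\R}\E\big|\widehat X_k(t)-\omega t\big|_\T\quad(0\le k\le K),\qquad a_{K+1}=0 .
\]

Fix $k\le K$ and $t$. Let $h$ refer to the $k$-th locking relay, and let $D,B,\ell$ refer to $\mathcal C_k$. The interval
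\[
\big[\,t-h(t)-\ell(t-h(t)),\ t\,\big]
\]
has mean length at most $CT_k$ and is independent of the spontaneous flips. We choose $\epsilon_k$, independently of $K$, so that the probability of a spontaneous flip in block $k$ during this interval is at most $\delta_k$.

Let $s\in[t-h(t),t]$ be the time of the sample which, according to the schedule, is shown by the copy used in $\widehat X_k(t)$. If there is no spontaneous flip as above, then Lemma \ref{relay}, \eqref{lock} and Proposition \ref{clock}(d) give
\begin{align*}
\widehat X_k(t)-\omega t\equiv{}&\big[\widehat X_{k+1}(s)\big]-\omega s+(\omega_k-\omega)(t-s)\\
&+D(t)-D(s)+B(t,u)-B(s,u').
\end{align*}
The time $s$ depends only on the choice of the copy and on the ring times and sample times of the $k$-th locking relay. No clock and no higher locking relay ever reads this relay. Hence $s$ is independent of the marks of $\mathcal C_k$, of the trajectory of block $k+1$, and of the other seeds involved. We condition on $s$ and use \eqref{omega}, Proposition \ref{clock}(b) and $\E h(t)\le CT_k$. This yields $a_k\le a_{k+1}+C\delta_k$. Summing over $k$ and taking $\delta$ small, we obtain
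\begin{equation}\label{time}
\E\big|\widehat X_0(t)-\omega t\big|_\T\le C\delta\le\frac18\qquad\text{for all $t\in\R$ and all $K$.}
\end{equation}

{\bf Step 4. Removing the truncation.}
Regard $\mu^K_t$ as a law on $\mathcal X$ by freezing all other sites at $0$. Along a subsequence, $\mu^K_0$ converges weakly to a law $\mu_0$. The rates of the truncated system are uniformly bounded. They agree with those of the full system on the union $\Lambda_K$ of the blocks $0,\dots,K-1$, and $\Lambda_K\uparrow\Z$. For a local function $\varphi$ and $t\ge0$, differentiation of $s\mapsto\mu^K_s(P_{t-s}\varphi)$ gives
\[
\big|\mu^K_t(\varphi)-\mu^K_0(P_t\varphi)\big|\le C'\int_0^t\sum_{x\notin\Lambda_K}\Delta_{P_v\varphi}(x)\,{\rm d}v .
\]
By \eqref{osc} and dominated convergence, the right side tends to $0$. Thus $\mu^K_t\to\mu_t:=\mu_0P_t$ along the subsequence. In particular, $\mu_{1/\omega}=\mu_0$. Extending $\mu_t$ periodically, we get the laws of an entire solution of the autonomous equation.

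Since $\widehat X_0$ is local, \eqref{time} holds under $\mu_t$. If $\tau'$ is any period of $\mu_t$, then \eqref{time} implies $|j\omega\tau'|_\T\le\frac14$ for all $j\in\Z$. The only subgroup of $\T$ inside $[-\frac14,\frac14]$ is trivial, so $\omega\tau'\in\Z$. Hence the minimal period is $1/\omega$, and (i) is proved.

{\bf Step 5. Translation invariance.}
We now omit the spontaneous flips and nest the blocks. A block of level $0$ is a clock of level $0$ followed by its locking relay. A block of level $k+1$ consists of $m$ blocks of level $k$, followed by the relay that joins their clocks into a clock of level $k+1$, and then by the locking relay of this clock. Each locking relay samples the corrected reading of the enclosing block. Take blocks $\mathcal B_0\subset\mathcal B_1\subset\cdots$ such that $\mathcal B_k$ is the second sub-block of $\mathcal B_{k+1}$. Their union is $\Z$.

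Give the cells of the clocks of level $0$ the order $0$. The {\em type} of a binary site consists of the following data: its order, the kind of device it belongs to, the position of its cell in the relay, its index $v$, and, for a locking relay, the position of its block in the enclosing one. There is an integer $j_0$ such that there are at most $2^{j_0(k+1)}$ types of order $k$.

Let $S=\{0,1,\mathsf a,\mathsf b,\#\}$. After each binary site of order $k$ we insert a word of length $j_0(k+1)$ in $\mathsf a,\mathsf b$ which encodes its type, followed by $\#$. A cell of order $k$ still occupies at most $C'2^k$ sites, and $|\mathcal B_k|\le C'm^k$. All blocks of one level have the same geometry. So the type of a site determines the relative positions of the sites that it reads, and its flip rate as a function of their values.

Define the rates for an arbitrary $\eta\in S^\Z$ as follows. If $\eta_x\in\{0,1\}$ and $x$ is followed by the word of a type and by $\#$, then $\eta_x$ flips at the rate prescribed by this type. Here any symbol other than $0,1$ is read as $0$. All other rates vanish. These rates are translation invariant, and a type of order $k$ has rate at most $C'8^{-k}$. In particular they are continuous and satisfy (C1).

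Change the symbol at a site $y\ne x$. If this does not alter the type at $x$, or its absence, the estimates of Step 2 apply. Otherwise, in each of the two configurations either the rate at $x$ is zero, or the word of $x$ together with its $\#$ reaches $y$. In the latter case the order of $x$ is at least $(|x-y|-1)/j_0-1$, so the rate is exponentially small in $|x-y|$. Hence (C2$_\alpha$) holds.

In Step 3 we used the disjointness of the clocks only to choose $\epsilon_k$. So, after truncation to $\mathcal B_K$, that step applies to the chain of enclosing blocks of every block of level $0$. Step 4 applies with $\Lambda_K=\mathcal B_{K-1}$ and with all words in place. We obtain laws $\mu_t$ of period $1/\omega$ under which \eqref{time} holds in every block of level $0$.

Average $\mu_0$ over the translations that bring a point of $\mathcal B_K$ to the origin, and let $\tilde\mu_0$ be a limit point as $K\to\infty$. Then $\tilde\mu_t=\tilde\mu_0P_t$ is translation invariant and has period $1/\omega$. The event that a block of level $0$ begins at the origin is local and depends only on the words, which never change. Its probability under $\tilde\mu_t$ is therefore constant, and it is at least $\inf_Km^K/|\mathcal B_K|>0$. Conditionally on this event, \eqref{time} holds under $\tilde\mu_t$. As in Step 4, the minimal period is $1/\omega$. This proves (ii).
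\end{proof}

\begin{coro}
Let $\alpha>1$. The following statements are equivalent.
\begin{enumerate}
\item $\alpha\ge3$.
\item For every equation \eqref{SDE} satisfying {\rm(C1)} and {\rm(C2$_\alpha$)}, all entire solutions are stationary in distribution.
\item For every such equation and every initial law, all limit laws are invariant.
\item No such equation has a solution that is periodic but not stationary in distribution.
\end{enumerate}
The equivalence also holds within the class of translation invariant equations, and within the class of equations with strictly positive rates.
\end{coro}

\begin{proof}
By Theorem \ref{thmone} and Corollary \ref{stable}, (1) implies (2) and (3). Each of these implies (4), and (4) implies (1) by Theorem \ref{thmtwo}.
\end{proof}

\begin{remark}\rm
The rates in Theorem \ref{thmtwo}(i) are not bounded below uniformly in $x$, and in (ii) three of the five symbols never change. For $2\le\alpha<3$ we do not know whether translation invariance and strictly positive rates can be achieved together.
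\end{remark}

\section{Applications}

\begin{example}\rm
Let $S=\{-1,1\}$, and let the spin at $x$ flip at rate
\[
\Big(1+\exp\Big\{2\beta\eta_x\Big(h_x+\sum_{y\ne x}K_{xy}\eta_y\Big)\Big\}\Big)^{-1},\qquad |K_{xy}|\le|x-y|^{-3}.
\]
The inverse temperature $\beta$, the fields $h_x$ and the signs of the couplings are arbitrary. We do not assume that $K_{xy}=K_{yx}$, so there may be no reversible law. After relabelling the two states, (C1) and (C2$_3$) hold. By Theorem \ref{thmone} every entire solution is stationary in distribution. Thus this chain has no non-stationary entire solution of any of the recurrent types considered in \cite{LL}.
\end{example}

\begin{example}\rm
Let $1<\alpha<3$, and let $\nu_1,\dots,\nu_d>0$ be rationally independent, with $d\ge2$. For each $j$ take the equation of Theorem \ref{thmtwo}(i) with a solution whose law $\mu^j_t$ has minimal period $2\pi/\nu_j$. Run these equations independently on the residue classes $j+d\Z$. The resulting autonomous equation has two states and positive rates, and it satisfies (C1) and (C2$_\alpha$). The map
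\[
(\theta_1,\dots,\theta_d)\mapsto\mu^1_{\theta_1/\nu_1}\otimes\cdots\otimes\mu^d_{\theta_d/\nu_d}
\]
is continuous and injective on $(\R/2\pi\Z)^d$. Its value at $(\nu_1t,\dots,\nu_dt)$ is the law of an entire solution at time $t$. Hence this solution is quasi-periodic in distribution with the prescribed spectrum of frequencies $\nu_1,\dots,\nu_d$, and it is not periodic.
\end{example}

\end{document}
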